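\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\crs}{\operatorname{cr}}

\begin{document}
\title{Automorphisms of asymptotic Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every biholomorphic automorphism of the universal asymptotic Teichm\"uller space is induced by a unique quasisymmetric homeomorphism of the circle. The corresponding statement holds for every bordered Riemann surface of finite topological type. The tangent space is analysed using Bergman projections of slowly varying partitions of unity.
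\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic Riemann surface with ideal boundary $\partial X$. A quasiconformal map on $X$ is asymptotically conformal if its Beltrami coefficient vanishes at infinity. Call two quasiconformal maps $u_1,u_2$ on $X$ equivalent if $u_2\circ u_1^{-1}$ is homotopic, relative to the ideal boundary, to an asymptotically conformal map. The equivalence classes form the asymptotic Teichm\"uller space $AT(X)$. It is a complex Banach manifold and a quotient of the Teichm\"uller space $T(X)$. It was introduced by Gardiner and Sullivan \cite{GS} for the unit disc $\D$, and by Earle, Gardiner and Lakic \cite{EGL1,EGL2} in general.

An orientation preserving circle homeomorphism $\sigma$ is symmetric if, for distinct points $z_1,z_2,z_3$,
\begin{equation}\label{sym}
\frac{|\sigma(z_1)-\sigma(z_2)|}{|\sigma(z_2)-\sigma(z_3)|}\to1
\quad\text{uniformly as } |z_1-z_2|=|z_2-z_3|\to0 .
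\end{equation}
Symmetric maps are exactly the boundary values of asymptotically conformal self-maps of $\D$ \cite{GS}. Thus $AT(\D)=\mathrm{Sym}\backslash\mathrm{QS}$, where $\mathrm{QS}$ is the group of (orientation preserving) quasisymmetric homeomorphisms of the circle and $\mathrm{Sym}$ is the subgroup of symmetric ones.

A quasiconformal homeomorphism $f$ induces biholomorphic maps $R_f[u]=[u\circ f]$ of both kinds of Teichm\"uller space. Such maps are called geometric. Royden \cite{Ro} proved that all automorphisms of $T(X)$ are geometric when $X$ is closed. Apart from a few low dimensional exceptions, this was extended to punctured surfaces by Earle and Kra \cite{EK}, to finite topological type by Earle and Gardiner \cite{EG}, to finite genus by Lakic \cite{La}, and to all surfaces by Markovi\'c \cite{Ma}. We consider the same question for $AT(X)$ (see \cite{EGL2,Fu1,Mat} for background).

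\begin{problem}\label{prob}
Is every biholomorphic automorphism of $AT(\D)$ geometric? More generally, is this so for $AT(X)$?
\end{problem}

The geometric automorphisms of $AT(X)$ were studied in \cite{EGL2,Fu2}. Other results show that $AT(X)$ remembers much less about $X$ than $T(X)$ does. Fujikawa \cite{Fu1} showed that it is unchanged when finitely many points are removed from $X$, and Miyachi \cite{Mi} obtained further isomorphisms by surgery along closed curves. Fletcher \cite{Fl} showed that its tangent space, when nonzero, is always isomorphic to $\ell^\infty/c_0$. To our knowledge Problem \ref{prob} has remained open for the disc. We settle it.

\begin{theorem}\label{thm1}
Every biholomorphic automorphism of $AT(\D)$ equals $R_f$ for a unique $f\in\mathrm{QS}$. In particular $\mathrm{Aut}(AT(\D))\cong\mathrm{QS}$.
\end{theorem}

This is a special case of the following asymptotic counterpart of the theorem of Earle and Gardiner.

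\begin{theorem}\label{thm2}
Let $X$ and $Y$ be Riemann surfaces with finitely generated fundamental groups and nonempty ideal boundaries. Every biholomorphic map $AT(X)\to AT(Y)$ is induced by a unique quasisymmetric homeomorphism $\partial X\to\partial Y$. Consequently:
\begin{enumerate}
\item every biholomorphic automorphism of $AT(X)$ is geometric;
\item $AT(X)$ and $AT(Y)$ are biholomorphic if and only if $X$ and $Y$ have the same number of ideal boundary curves.
\end{enumerate}
\end{theorem}

\begin{remark}
The ``if'' part of (2) is an instance of Miyachi's reduction \cite{Mi}. Statement (1) can fail for infinite topological type. This follows easily from Fujikawa's theorem, as explained in Section \ref{sec-example}.
\end{remark}

\subsection{The tangent space}
Throughout, $M$ and $M'$ denote finite disjoint unions of copies of $\D$. For Theorem \ref{thm1} the reader may take $M=M'=\D$. The spaces $T(M)$ and $AT(M)$ are the products over the components.

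Let $A(M)$ be the space of integrable holomorphic quadratic differentials with the $L^1$ norm, and let $Z(M)=A(M)^*$. Each element of $Z(M)$ has the form $v_\mu(q)=\int_M\mu q$ for a Beltrami differential $\mu$ with $\|\mu\|_\infty=\|v_\mu\|$. Let $Z_0(M)$ be the closure of the set of $v_\mu$ with $\mu$ compactly supported. The tangent space to $AT(M)$ at the base point is
\[
\hZ(M)=Z(M)/Z_0(M),
\]
with the quotient norm. We abbreviate $A=A(\D)$ and $Z=Z(\D)$.

Royden's method recovers a surface from its integrable quadratic differentials. No nonzero such differential is cotangent to $AT(M)$. What we recover first is therefore a space attached to $M$ at infinity.

\subsection{The corona}
Let $G$ be the group of conformal automorphisms of $\D$. Fix a left invariant Riemannian metric on $G$ such that $h\mapsto h(0)$ is $1$-Lipschitz for the hyperbolic distance $\rho$ on $\D$. Write $|h|$ for the distance from $h$ to the identity.

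A \emph{frame} is a conformal map of $\D$ onto a component of $M$. The group $G$ acts on the right on the set $\F$ of frames. We put $d(g,gh)=|h|$, and frames of different components are at infinite distance.

\begin{definition}
Let $\overline\F$ be the compactification of $\F$ whose continuous functions are the bounded uniformly continuous functions on $\F$. The \emph{corona} of $M$ is the compact space $\Omega=\overline\F\setminus\F$.
\end{definition}

The action of $G$ extends to a jointly continuous action on $\overline\F$. The map $b(g)=g(0)$ extends continuously and gives a $G$-invariant surjection $b:\Omega\to\partial M$. Objects associated with $M'$ carry a prime.

For $g\in\F$ and $q\in A$, let $g_*q\in A(M)$ be the push-forward, extended by zero to the other components. For $v\in Z(M)$ set $(L_gv)(q)=v(g_*q)$. This is a bounded uniformly continuous function of $g$, because $\|h_*q-q\|\to0$ as $h\to1$ in $G$. It vanishes at infinity when $v\in Z_0(M)$. Passing to the limit we obtain linear maps of norm at most one,
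\[
L_x:\hZ(M)\to Z\quad(x\in\Omega),\qquad L_{xh}=L_hL_x\quad(h\in G).
\]
Theorems \ref{thm1} and \ref{thm2} rest on the next two results.

\begin{theorem}\label{thm3}
Let $U:\hZ(M)\to\hZ(M')$ be a surjective complex linear isometry. There are a $G$-equivariant homeomorphism $\Phi:\Omega\to\Omega'$ and a unimodular function $\theta$ on $\Omega$ such that $L_x=\theta(x)L_{\Phi(x)}U$ for all $x\in\Omega$.
\end{theorem}

\begin{theorem}\label{thm4}
For every $G$-equivariant homeomorphism $\Phi:\Omega\to\Omega'$ there is a symmetric homeomorphism $\sigma:\partial M\to\partial M'$ with $b'\circ\Phi=\sigma\circ b$.
\end{theorem}

\begin{remark}
Rigidity of coronas often depends on set theory. For instance, Brian's theorem \cite{Br} implies that under the continuum hypothesis $\beta\Z\setminus\Z$ has a $\Z$-equivariant homeomorphism exchanging the two ends of $\Z$. Theorem \ref{thm4} needs no additional axioms.
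\end{remark}

\subsection{Holomorphic partitions of unity}
Our starting point is an idea of Luo and Markovi\'c \cite{LM}. To prove unique extremality of affine maps, they cut a quadratic differential along a lattice, applied the Bergman projection to the pieces, and recombined them with slowly varying weights. The exponential decay of the kernel makes the resulting error small. We use this device with a Fuchsian lattice to show that the maps $L_x$ determine the norm of $\hZ(M)$. The same lattice then gives a description of the cotangent space by measures.

Several other ideas are borrowed. The weights come from the usual proof that the hyperbolic plane has Yu's property A \cite{Yu}. The maps $L_x$ are analogues of the limit operators used by Su\'arez \cite{Su} to compute essential norms, and of McMullen's geometric limits of quadratic differentials \cite{Mc}. The use of $L$-summands to study isometries is classical \cite{HWW}.

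\subsection{Organization}
Section \ref{sec-pre} collects standard facts. Section \ref{sec-berg} constructs the partition of unity and computes the norm. Theorems \ref{thm3} and \ref{thm4} are proved in Sections \ref{sec-dual} and \ref{sec-corona}, and Theorems \ref{thm1} and \ref{thm2} in Section \ref{sec-main}.

\section{Teichm\"uller spaces and the corona}\label{sec-pre}

\subsection{Facts from Teichm\"uller theory}
We use the following known results, for which \cite{GL} is a general reference.

\begin{enumerate}
\item[(T1)] The Bers embedding, followed by the inverse of its derivative at the base point, realises $T(M)$ as a bounded domain in $Z(M)$ with base point $0$. The projection from Beltrami coefficients to $T(M)$ is holomorphic, with derivative $\mu\mapsto v_\mu$ at $0$. We have $L_g[u]=[u\circ g]$ for every frame $g$. The complex manifold $AT(M)$ is the image of $T(M)$ in $\hZ(M)$, which is a bounded domain \cite{GS,EGL1,EMS}.

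\item[(T2)] The $K$-quasiconformal self-maps $u$ of $\D$ fixing $0$ form a compact set for uniform convergence. On this set $u\mapsto[u]\in Z$ is weak$^*$ continuous. (On bounded sets, weak$^*$ convergence is locally uniform convergence of the corresponding Schwarzian derivatives.)

\item[(T3)] A holomorphic map $\varphi:\D\to T(\D)$ with $\varphi(0)=0$ satisfies $\|\varphi'(0)\|\le1$. This is the infinitesimal Royden--Gardiner theorem; see \cite{EKK}.

\item[(T4)] Every surjective complex linear isometry of $A$ has the form $\theta h_*$ with $|\theta|=1$ and $h\in G$; see \cite{EG,Ma}.
\end{enumerate}

For a fixed $u$ the maps $u\circ g$ are uniformly quasiconformal. So (T1) and (T2) give
\begin{equation}\label{into}
L_x\big(AT(M)\big)\subset T(\D),\qquad x\in\Omega .
\end{equation}

\subsection{Subsets of the corona}
For $S\subset\F$ put $S^*=\overline S\cap\Omega$ and $D_S=\min\{1,d(\cdot,S)\}$. The function $D_S$ extends continuously to $\overline\F$.

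Suppose a net of frames $g_i$ tends to $x$ and $d(g_i,S)\le r$. Since closed balls in $G$ are compact and the action is continuous, $xh\in\overline S$ for some $|h|\le r$. In particular $\overline S$ is the zero set of $D_S$, and $S_1^*\subset S^*G$ whenever $S_1$ lies in a bounded neighbourhood of $S$.

We call $S$ $r$-separated if distinct points of $S$ are at distance at least $r>0$. In that case each bounded function on $S$ has a bounded uniformly continuous extension, so $\overline S$ is the Stone--\v Cech compactification of $S$. The clopen subsets of $S^*$ are then the sets $Y^*$ with $Y\subset S$, and $Y_1^*\subset Y_2^*$ if and only if $Y_1\setminus Y_2$ is finite.

\subsection{The lattice}
Fix a torsion free cocompact Fuchsian group $\Gamma\subset G$ such that
\begin{equation}\label{sparse}
\sum_{\gamma\in\Gamma\setminus\{1\}}|\gamma'(0)|^2\le\frac12 .
\end{equation}
The series converges for every Fuchsian group, so by residual finiteness (\ref{sparse}) holds after passing to a subgroup of finite index. Let $W\subset\D$ be a compact fundamental polygon. Let $\Lambda\subset\F$ consist of one $\Gamma$-orbit for each component of $M$. Then $\Lambda$ is separated, the sets $\lambda(W)$ with $\lambda\in\Lambda$ tile $M$, and $\Omega=\Lambda^*G$.

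The group $\Gamma$ acts freely on $\Lambda^*$. Indeed, if $\gamma\ne1$ then all its orbits in $\Lambda$ are infinite. Hence $\Lambda=Y\sqcup Y\gamma$ for some $Y$, and $\gamma$ interchanges $Y^*$ and its complement.

\section{The Bergman projection and the partition of unity}\label{sec-berg}

The Bergman projection of an integrable quadratic differential $f$ on $\D$ is
\[
Pf(z)=\int_\D K(z,w)f(w)\,|dw|^2,\qquad
K(z,w)=\frac3\pi\,\frac{(1-|w|^2)^2}{(1-z\overline w)^4},
\]
where $|dw|^2$ is Euclidean area. It is a bounded projection of $L^1$ onto $A$ commuting with $G$. On $M$ we apply it to each component. The substitution $\zeta=(z-w)/(1-z\overline w)$ gives, for every $w$,
\begin{equation}\label{moment}
\int_\D|K(z,w)|\,\rho(z,w)\,|dz|^2=\frac3\pi\int_\D\rho(\zeta,0)\,|d\zeta|^2=:C_0<\infty .
\end{equation}
This is the form in which we need the kernel decay used in \cite{LM}.

\begin{lemma}\label{partition}
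For every $\epsilon>0$ there are a partition of unity $\{\chi_\lambda\}_{\lambda\in\Lambda}$ on $M$ by compactly supported functions and a compact set $\mathcal K\subset A$ with the following properties. For every $q\in A(M)$, the differentials $P_\lambda q=P(\chi_\lambda q)$ satisfy
\begin{enumerate}
\item $\sum_\lambda P_\lambda q=q$;
\item $\sum_\lambda\|P_\lambda q\|\le(1+\epsilon)\|q\|$;
\item $P_\lambda q\in\|\chi_\lambda q\|\cdot\lambda_*(\mathcal K)$ for every $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth compactly supported $\psi\ge0$ on $\D$ whose $\Gamma$-translates sum to $1$. The functions $\psi_\lambda=\psi\circ\lambda^{-1}$ form a partition of unity on $M$, and $\sum_\lambda|\nabla\psi_\lambda|\le C_1$ in the hyperbolic metric. Identify each component with the upper half-plane and put
\[
\chi_\lambda(x+iy)=\frac1R\int_0^R\psi_\lambda(x+ie^ty)\,dt .
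\]
This is again a partition of unity, and
\[
\sum_\lambda|y\,\partial_y\chi_\lambda|\le\frac2R,\qquad
\sum_\lambda|y\,\partial_x\chi_\lambda|\le\frac1R\int_0^RC_1e^{-t}\,dt\le\frac{C_1}R .
\]
Therefore $\sum_\lambda|\chi_\lambda(z)-\chi_\lambda(w)|\le(C_1+2)\rho(z,w)/R$ on each component. Since $Pq=q$, we have
\[
(P_\lambda q-\chi_\lambda q)(z)=\int K(z,w)\big(\chi_\lambda(w)-\chi_\lambda(z)\big)q(w)\,|dw|^2 .
\]
By (\ref{moment}) it follows that $\sum_\lambda\|P_\lambda q-\chi_\lambda q\|\le C_0(C_1+2)\|q\|/R$. This proves (2) for large $R$. Property (1) follows from the continuity of $P$.

Once $R$ is fixed, all functions $\chi_\lambda\circ\lambda$ are supported in one compact subset of $\D$. If $f$ is supported there and $\|f\|_1\le1$, then $Pf$ is holomorphic and uniformly bounded on a fixed neighbourhood of $\overline\D$. The closure $\mathcal K$ of the set of these $Pf$ is compact in $A$, and (3) holds.
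\end{proof}

\begin{proposition}\label{norm}
For $v\in\hZ(M)$ we have $\|v\|=\sup_{x\in\Omega}\|L_xv\|$.
\end{proposition}

\begin{proof}
Let $s\le\|v\|$ be the supremum, and let $\tilde v\in Z(M)$ represent $v$. Fix $\epsilon>0$ and apply Lemma \ref{partition}. For all $\lambda$ outside a finite set $\Lambda_0$,
\[
|\tilde v(\lambda_*p)|\le s\|p\|+\epsilon\qquad\text{for every }p\in\mathcal K .
\]
Otherwise this fails for distinct $\lambda_i$ and some $p_i\to p$ in $\mathcal K$. A cluster point $x$ of the $\lambda_i$ then satisfies $|(L_xv)(p)|\ge s\|p\|+\epsilon$, which is impossible.

The functional $\tilde v\circ P$ on $L^1$ is given by some $\mu\in L^\infty$. Put $\chi=\sum_{\lambda\in\Lambda_0}\chi_\lambda$. Then $v_{\chi\mu}\in Z_0(M)$, and
\[
|(\tilde v-v_{\chi\mu})(q)|\le\sum_{\lambda\notin\Lambda_0}|\tilde v(P_\lambda q)|
\le\sum_\lambda\big(s\|P_\lambda q\|+\epsilon\|\chi_\lambda q\|\big)
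\le(s+s\epsilon+\epsilon)\|q\| .
\]
Letting $\epsilon\to0$ gives $\|v\|\le s$.
\end{proof}

\begin{lemma}\label{isometry}
If $F:AT(M)\to AT(M')$ is biholomorphic and $F(0)=0$, then $DF(0)$ is a surjective isometry.
\end{lemma}

\begin{proof}
Let $\|v\|<1$ and represent $v$ by $v_\mu$ with $\|\mu\|_\infty<1$. The coefficients $t\mu$ give a holomorphic map $\varphi:\D\to AT(M)$ with $\varphi(0)=0$ and $\varphi'(0)=v$. By (\ref{into}) we may apply (T3) to $L_y\circ F\circ\varphi$. Thus $\|L_yDF(0)v\|\le1$ for all $y\in\Omega'$, and Proposition \ref{norm} gives $\|DF(0)\|\le1$. The same holds for $F^{-1}$.
\end{proof}

\section{The cotangent space}\label{sec-dual}

Let $H=\hZ(M)^*$, viewed as the annihilator of $Z_0(M)$ in $A(M)^{**}$. For $x\in\Omega$ define $\iota_x:A\to H$ by $(\iota_xq)(v)=(L_xv)(q)$, and put $E_x=\iota_x(A)$. Since $\iota_{xh}=\iota_xh_*$, the space $E_x$ depends only on the orbit $xG$. Our aim is to recognise these subspaces from the norm of $H$ alone.

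\subsection{Measure valued quadratic differentials}
For $z\in\D$ define
\[
J(z):A(M)\to\ell^1(\Lambda),\qquad J(z)q=\big((\lambda^*q)(z)\big)_{\lambda\in\Lambda},
\]
where $\lambda^*q=(q\circ\lambda)(\lambda')^2$. The mean value inequality gives $\sum_\lambda\sup_{|z|\le r}|\lambda^*q|\le C_r\|q\|$ for $r<1$. By the Cauchy estimates, $J$ is holomorphic in the operator norm.

For $\ell\in H$ put $m_\ell(z)=J(z)^{**}\ell$. This is a functional on $\ell^\infty(\Lambda)=C(\overline\Lambda)$, that is, a complex Radon measure on $\overline\Lambda$. It depends holomorphically on $z$. By the mean value property, point evaluations belong to $Z_0(M)$, so $m_\ell(z)$ is carried by $\Lambda^*$. From $(\lambda\gamma)^*=\gamma^*\lambda^*$ we get
\begin{equation}\label{equiv}
m_\ell(z)(Y\gamma)=\gamma'(z)^2\,m_\ell(\gamma z)(Y)
\end{equation}
for $\gamma\in\Gamma$ and Borel sets $Y\subset\Lambda^*$.

\begin{lemma}\label{dualnorm}
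For $\ell\in H$ we have $\|\ell\|=\int_W\|m_\ell(z)\|\,|dz|^2$.
\end{lemma}

\begin{proof}
The tiling gives $\|q\|=\int_W\|J(z)q\|\,|dz|^2$ for $q\in A(M)$. Divide $W$ into finitely many pieces $W_j$ of areas $w_j$, and choose $z_j\in W_j$, so that
\[
\sum_j\int_{W_j}\|J(z)-J(z_j)\|\,|dz|^2\le\epsilon<1 .
\]
The map $\Sigma q=(w_jJ(z_j)q)_j$, with values in an $\ell^1$-sum of copies of $\ell^1(\Lambda)$, satisfies
\[
(1-\epsilon)\|q\|\le\|\Sigma q\|\le(1+\epsilon)\|q\| .
\]
Both bounds pass to $\Sigma^{**}$. Moreover $\|\Sigma^{**}\ell\|=\sum_jw_j\|m_\ell(z_j)\|$ differs from the integral in the statement by at most $\epsilon\|\ell\|$. Let $\epsilon\to0$.
\end{proof}

The map $\Sigma$ also embeds $A$ in $\ell^1$. Hence $A$ has the Schur property: weakly null sequences in $A$ tend to zero in norm.

Given a Radon measure $\nu$ on $\Lambda^*$ and $q\in A$, define $\ell_{\nu,q}\in H$ by $\ell_{\nu,q}(v)=\int(L_xv)(q)\,d\nu(x)$. For $f\in C(\overline\Lambda)$ we have
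\[
\big(L_xJ(z)^*f\big)(q)=\sum_{\gamma\in\Gamma}f(x\gamma)\,(\gamma^*q)(z).
\]
This is immediate for $x\in\Lambda$, and it extends to $x\in\Lambda^*$ since the series converges uniformly in $x$. Writing $\nu_\gamma$ for the image of $\nu$ under $x\mapsto x\gamma$, we obtain
\begin{equation}\label{series}
m_{\ell_{\nu,q}}(z)=\sum_{\gamma\in\Gamma}(\gamma^*q)(z)\,\nu_\gamma .
\end{equation}

\subsection{$L$-summands}
A subspace $E\subset H$ is an $L$-summand if $H=E\oplus E'$ with $\|e+e'\|=\|e\|+\|e'\|$ for all $e\in E$ and $e'\in E'$.

\begin{lemma}\label{leaf}
For $x\in\Omega$, the map $\iota_x$ is an isometric embedding and $E_x$ is an $L$-summand. If $y\in\Omega$ and $L_y=\theta L_x$ with $|\theta|=1$, then $y=x$ and $\theta=1$.
\end{lemma}

\begin{proof}
For the first assertion we may assume $x\in\Lambda^*$. By (\ref{series}), the measure of $\iota_xq$ is $\sum_\gamma(\gamma^*q)(z)\delta_{x\gamma}$. The points $x\gamma$ are distinct, so Lemma \ref{dualnorm} gives $\|\iota_xq\|=\|q\|$.

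Given $\ell\in H$, consider the holomorphic function $q(z)=m_\ell(z)(\{x\})$. By (\ref{equiv}) we have $m_\ell(z)(\{x\gamma\})=(\gamma^*q)(z)$. Hence $q\in A$, and the measure of $\iota_xq$ is the restriction of $m_\ell(z)$ to $x\Gamma$. So $\ell\mapsto\iota_xq$ is a linear projection onto $E_x$, and $\|\ell\|=\|\iota_xq\|+\|\ell-\iota_xq\|$.

Distinct $\Gamma$-orbits in $\Lambda^*$ thus give distinct summands. If $L_y=\theta L_x$ then $E_y=E_x$, and so $y=xh$ for some $h\in G$. Since $\iota_x$ is injective, $h_*q=\theta q$ for all $q\in A$. Taking $q=dz^2$ and $q=z\,dz^2$ shows that $h$ is the identity and $\theta=1$.
\end{proof}

\begin{proposition}\label{summand}
Every $L$-summand $E\subset H$ that is linearly isometric to $A$ equals $E_x$ for some $x\in\Lambda^*$.
\end{proposition}

\begin{proof}
We use the following consequence of the parallelogram law. If two complex measures satisfy $\|m\pm m'\|=\|m\|+\|m'\|$ for both signs, they are mutually singular. In particular two nonzero elements of $A$, and hence of $E$, never satisfy these two equalities.

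Fix $0\ne\ell\in E$. Choose a dense sequence $z_j$ in $\D$ and numbers $c_j>0$ such that $\kappa=\sum_jc_j|m_\ell(z_j)|$ is finite. A Borel set is $\kappa$-null if and only if it is $|m_\ell(z)|$-null for every $z$. So $\kappa\neq0$, and by (\ref{equiv}) the family of $\kappa$-null sets is $\Gamma$-invariant.

\emph{Step 1: $|m_\ell(z)|$ and $\kappa$ have the same null sets for almost every $z$.}
The map $m_\ell$ is holomorphic with values in $L^1(\kappa)$. Thus $m_\ell(z)=\big(\sum_kf_kz^k\big)\kappa$, where $\sum_k\|f_k\|_{L^1(\kappa)}r^k<\infty$ for all $r<1$. For $\kappa$-almost every $y$, the series $\sum_kf_k(y)z^k$ converges on $\D$. It is not identically zero, because the common zero set of the $f_k$ is $\kappa$-null. It therefore has countably many zeros, and Fubini's theorem proves the claim.

\emph{Step 2: if $\ell_1\in H$ and $m_{\ell_1}(z)\ll\kappa$ for all $z$, then $\ell_1\in E$.}
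Write $\ell_1=e+e'$ with $e\in E$ and $e'\in E'$. Apply Lemma \ref{dualnorm} to the equalities $\|\ell\pm e'\|=\|\ell\|+\|e'\|$ and $\|e\pm e'\|=\|e\|+\|e'\|$. For almost every $z\in W$ we find that $m_{e'}(z)$ is singular to both $m_\ell(z)$ and $m_e(z)$. By Step 1 it is singular to $\kappa$, and hence to $m_{\ell_1}(z)$. But $m_{e'}=m_{\ell_1}-m_e$, so $m_{e'}(z)=0$ for almost every $z\in W$. Thus $e'=0$.

\emph{Step 3: $\kappa$ has a point mass.}
For $f\in L^1(\kappa)$ put $Vf=\ell_{f\kappa,\,dz^2}$. By (\ref{series}), the invariance of null sets, and Step 2, the bounded operator $V$ takes values in $E$. By (\ref{series}) and (\ref{sparse}),
\[
\|J(0)\|\,\|Vf\|\ge\|m_{Vf}(0)\|=\Big\|\sum_\gamma\gamma'(0)^2(f\kappa)_\gamma\Big\|\ge\frac12\|f\|_{L^1(\kappa)} .
\]
So $L^1(\kappa)$ embeds in $A$ and has the Schur property. A Radon measure without point masses is nonatomic, and its $L^1$ space contains a Rademacher sequence, which is weakly null and of constant nonzero norm. Hence $\kappa(\{x\})>0$ for some $x$.

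Now every point of $x\Gamma$ has positive $\kappa$-measure, so $E_x\subset E$ by Step 2. If the inclusion were strict, $E$ would contain a nonzero element of the summand complementary to $E_x$. This contradicts the first paragraph of the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $x\in\Omega$. The surjective isometry $(U^{-1})^*$ takes $E_x$ to an $L$-summand isometric to $A$. By Proposition \ref{summand} this summand is $E_{x'}$ for some $x'\in\Omega'$. By (T4),
\[
(U^{-1})^*\iota_x=\theta\,\iota_{x'}h_*=\theta\,\iota_{x'h}
\]
for some $h\in G$ and $|\theta|=1$. With $y=x'h$ this says
\begin{equation}\label{graph}
L_x=\theta L_yU .
\end{equation}
By Lemma \ref{leaf}, the pair $(y,\theta)$ is determined by $x$. Set $\Phi(x)=y$. The same construction for $U^{-1}$ gives the inverse of $\Phi$. Applying $L_k$, $k\in G$, to (\ref{graph}) shows that $\Phi$ is equivariant.

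The functions $x\mapsto(L_xv)(q)$ are continuous, so the triples $(x,y,\theta)$ satisfying (\ref{graph}) form a compact set. Hence $\Phi$ has closed graph and is a homeomorphism. \qed

\section{Equivariant homeomorphisms of the corona}\label{sec-corona}

In this section $\Phi:\Omega\to\Omega'$ is any $G$-equivariant homeomorphism. We find $\sigma$ by following what $\Phi$ does to families of geodesics.

\begin{lemma}\label{section}
If $S\subset\F$ is $10$-separated, then $\Phi(S^*)=(S')^*$ for some $1$-separated set $S'\subset\F'$.
\end{lemma}

\begin{proof}
Put $C=\Phi(S^*)$, and extend $D_S\circ\Phi^{-1}$ to a continuous function $u\ge0$ on $\overline{\F'}$. Its zero set in $\Omega'$ is $C$. We have $D_S(sh)=\min\{1,|h|\}$ for $s\in S$ and $|h|\le2$, and by continuity also for $s\in S^*$. Equivariance now gives, for $y\in\Omega'$:
\begin{enumerate}
\item[(a)] if $y\in C$, $yh\in C$ and $|h|\le2$, then $h=1$;
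\item[(b)] if $u(y)\le\frac12$, then $yh\in C$ for some $|h|\le1$.
\end{enumerate}
Let $S_1$ be the set of frames $g\in\F'$ with $u(g)\le\frac12$ and $u(g)\le u(gh)$ for all $|h|\le1$. These inequalities persist on $S_1^*$, so $S_1^*\subset C$ by (b).

Conversely, let a net of frames $g_i$ tend to $y\in C$. Choose $h_i$ minimising $u(g_ih)$ over $|h|\le2$. Any cluster point $h$ of the $h_i$ has $u(yh)=0$, so $h_i\to1$ by (a). Then $g_ih_i\in S_1$ eventually, and $g_ih_i\to y$. Thus $S_1^*=C$.

Let $S'$ be a maximal $1$-separated subset of $S_1$. For $y\in C$ there is $|h|\le1$ with $yh\in(S')^*\subset C$, and $h=1$ by (a). So $(S')^*=C$.
\end{proof}

\subsection{Chains}
Let $a_t\in G$ be the translation by hyperbolic distance $t$ along $(-1,1)$ towards $1$, and put $a=a_{10}$. A frame $g$ determines the unoriented geodesic $c(g)=g((-1,1))$. We use the shadowing lemma for the geodesic flow in the following form, obtained by lifting from a compact quotient (see \cite{FH}).

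\smallskip
\emph{For every $\epsilon>0$ there is $\delta>0$ with the following property. If frames $s_k$, indexed by an interval of integers, satisfy $d(s_ka,s_{k+1})<\delta$, then there are a frame $g$ and numbers $t_k$ with $9<t_{k+1}-t_k<11$ and $d(s_k,ga_{t_k})<\epsilon$.}
\smallskip

Suppose $S$ is $1$-separated and $S^*a=S^*$. Then $D_S(sa^{\pm1})\to0$ as $s\to\infty$ in $S$. Fix a small $\delta_0>0$, and draw an arrow from $s\in S$ to $s'\in S$ when $d(sa,s')<\delta_0$. Right multiplication by $a^{\pm1}$ is Lipschitz. So for $\delta_0$ small enough, each point has at most one incoming and one outgoing arrow, and all but finitely many points have both. By shadowing we may also assume that there are no cycles.

We call the components of this graph \emph{chains}. All but finitely many chains are bi-infinite. An \emph{end} is a one-sided infinite tail of a chain, considered up to finite sets. By shadowing, the points $s(0)$ converge along each end $e$ to a point of $\partial M$, so $b$ is constant on $e^*$.

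\begin{lemma}\label{ends}
For $Y\subset S$, the set $Y^*$ is $a$-invariant if and only if finitely many arrows join $Y$ and $S\setminus Y$. The minimal nonempty $a$-invariant clopen subsets of $S^*$ are exactly the sets $e^*$, where $e$ is an end.
\end{lemma}

\begin{proof}
Let $Y^+$ be the set of successors of points of $Y$. The errors $d(sa,s')$ of the arrows tend to zero at infinity, so $Y^*a=(Y^+)^*$. This equals $Y^*$ exactly when $Y$ and $Y^+$ differ by a finite set, which proves the first claim.

Let $Y$ be infinite with $Y^*$ invariant. Each bi-infinite chain meeting $Y$ in a finite nonempty set contributes an arrow leaving $Y$. Hence $Y$ meets some chain in an infinite set, and then it contains a tail. The sets $e^*$ are invariant and pairwise disjoint, so the second claim follows.
\end{proof}

Let $\xi\in\partial M$. Choose a frame $g$ with $g(1)=\xi$, and let $S=\{ga^k:k\ge0\}$. By Lemmas \ref{section} and \ref{ends}, $\Phi(S^*)=e^*$ for a single end $e$. So $b'\circ\Phi$ is constant on $S^*$, and we define $\sigma(\xi)$ to be its value.

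Since $b'\circ\Phi$ is $G$-invariant, it takes the same value on $Y^*$ for every set $Y$ in a bounded neighbourhood of $S$. Thus $\sigma(\xi)$ does not depend on $g$. It is also the value obtained from a backward orbit of $a$ converging to $\xi$.

\begin{lemma}\label{geodesics}
Let $g_n$, $n\ge1$, be frames whose geodesics $c(g_n)$ are pairwise at distance at least $10$. For large $n$, the map $\sigma$ takes the endpoints of $c(g_n)$ to the endpoints of a geodesic $c_n'$ in $M'$, and the $c'_n$ leave every compact set. Moreover, for every $x\in\{g_n:n\ge1\}^*$ and every large $N$, the point $\Phi(x)$ lies in the closure of
\[
Y_N=\{g'\in\F':c(g')=c'_n\text{ for some }n\ge N\}.
\]
\end{lemma}

\begin{proof}
Put $S_n=\{g_na^k:k\in\Z\}$. The set $S=\bigcup_nS_n$ is $10$-separated and its chains are the $S_n$. Write $\Phi(S^*)=(S')^*$ by Lemma \ref{section}. By Lemma \ref{ends}, $\Phi$ induces a bijection from the ends of $S$ to the ends of $S'$. An end converging to $\xi$ goes to one converging to $\sigma(\xi)$.

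We claim that for all large $n$ the two ends of $S_n$ go to the two ends of a single chain $S'_n$. Otherwise there are infinitely many bi-infinite chains $C_j$ of $S'$ whose ends come from $S_{n_j}$ and $S_{m_j}$ with $n_j\ne m_j$. Each index occurs at most twice, so we may assume that the pairs $\{n_j,m_j\}$ are disjoint. Write
\[
\Phi\Big(\big(\textstyle\bigcup_jS_{n_j}\big)^*\Big)=(Y')^*,\qquad Y'\subset S'.
\]
This set is $a$-invariant. However, $Y'$ contains a tail of each $C_j$ and misses a tail on the other side. So each $C_j$ has an arrow joining $Y'$ to its complement, contrary to Lemma \ref{ends}. This proves the claim.

For large $N$, only finitely many chains of $S'$ are not among the $S'_n$ with $n\ge N$. Their ends are the images of the ends of $S_1,\dots,S_{N-1}$. Removing these ends on both sides gives
\begin{equation}\label{tails}
\Phi\Big(\big(\textstyle\bigcup_{n\ge N}S_n\big)^*\Big)=\big(\textstyle\bigcup_{n\ge N}S'_n\big)^* .
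\end{equation}
The chains $S_n'$ are disjoint subsets of a separated set, so they leave every compact set. Their errors therefore tend to zero uniformly as $n\to\infty$. Hence $S'_n$ is shadowed within $\epsilon_n\to0$ by the frames along a geodesic $c'_n$. This geodesic has the required endpoints and stays within a fixed distance of the base points of $S'_n$, so the $c'_n$ leave every compact set.

Finally, (\ref{tails}) gives $D_{Y_N}(\Phi(x))\le\sup_{n\ge N'}\epsilon_n$ for every $N'\ge N$. Thus $D_{Y_N}(\Phi(x))=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}
Say that a sequence of geodesics \emph{shrinks to} $\xi$ if their endpoints tend to $\xi$ and are different from $\xi$. Each term of such a sequence is far from all sufficiently late terms. So Lemma \ref{geodesics} applies to a subsequence.

\smallskip
\emph{Step 1: $\sigma$ is a homeomorphism and $b'\circ\Phi=\sigma\circ b$.}
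The limit
\[
\tilde\sigma(\xi)=\lim_{\eta\to\xi,\ \eta\ne\xi}\sigma(\eta)
\]
exists for every $\xi$. Indeed, two different cluster values would give geodesics shrinking to $\xi$ whose endpoints have images a definite distance apart, contrary to Lemma \ref{geodesics}. Since these limits exist everywhere, $\tilde\sigma$ is continuous.

Let $O\subset\Omega$ be open and nonempty. Choose an open set in $\overline\F$ that meets $\Omega$ and whose closure meets $\Omega$ inside $O$. It contains a sequence of frames $g_n\to\infty$, and $\{g_n\}^*\subset O$. After passing to a subsequence, $g_n$ converges to a constant $\xi\in\partial M$ on $\overline\D$ minus one boundary point.

Choose a rotation $k\in G$ such that $k(\pm1)$ avoid this point and all the points $g_n^{-1}(\xi)$. Then $c(g_nk)$ shrinks to $\xi$. Apply Lemma \ref{geodesics} to a subsequence of $g_nk$. The image geodesics converge to $\tilde\sigma(\xi)$. So any cluster point $x\in O$ of the corresponding frames $g_n$ satisfies
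\[
b'(\Phi(x))=b'(\Phi(xk))=\tilde\sigma(\xi)=\tilde\sigma(b(x)).
\]
Thus $b'\circ\Phi=\tilde\sigma\circ b$ on a dense set, and hence everywhere. In particular $\sigma=\tilde\sigma$. The same argument for $\Phi^{-1}$ gives a continuous inverse of $\sigma$.

\smallskip
\emph{Step 2: $\sigma$ asymptotically preserves angles.}
Fix $0\le\alpha_1<\dots<\alpha_r<\pi$ and put $k_j(z)=e^{i\alpha_j}z$. Suppose that $c(g_nk_j)$ shrinks to the same point $\xi$ for every $j$. We claim that along a subsequence there are frames $g_n'\in\F'$ such that
\begin{equation}\label{angles}
(g'_n)^{-1}\sigma g_n\big(\{\pm e^{i\alpha_j}\}\big)\longrightarrow\{\pm e^{i\alpha_j}\}
\qquad(1\le j\le r),
\end{equation}
as unordered pairs.

By Step 1, the image geodesics $c'_{n,j}$ shrink to $\sigma(\xi)$. Pass to a subsequence so that, both in $M$ and in $M'$, any two of these geodesics with different indices $n$ are at least $10$ apart. Let $Y_{N,j}$ be the sets given by Lemma \ref{geodesics} for the frames $g_nk_j$, and take $x\in\{g_n\}^*$. The continuous function
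\[
y\mapsto\max_jD_{Y_{N,j}}(yk_j)
\]
vanishes at $\Phi(x)$, so it is less than $1/N$ at some frame $g'$. Hence $c(g'k_jh_j)=c'_{n_j,j}$ for some $n_j\ge N$ and $|h_j|<1/N$.

These $r$ geodesics all pass within $1/N$ of $g'(0)$, so the $n_j$ have a common value $n$. Taking $g'_n=g'$, we get $(g_n')^{-1}(c'_{n,j})=k_jh_j((-1,1))$. Letting $N\to\infty$ proves (\ref{angles}).

At any $\xi$ we can apply this with $r=3$, choosing the frames as in Step 1. Label each endpoint by its index $j$. In positive cyclic order the labels read $1,2,3,1,2,3$, and by (\ref{angles}) the same is true after applying $\sigma$. The reversed cyclic word is different. Therefore $\sigma$ preserves orientation on each circle.

\smallskip
\emph{Step 3: $\sigma$ is symmetric.}
For four points in either cyclic order on a circle put
\[
\crs(z_1,z_2,z_3,z_4)=\frac{|z_1-z_2|\,|z_3-z_4|}{|z_2-z_3|\,|z_4-z_1|}.
\]
This is invariant under M\"obius maps and under reversing the quadruple. We claim that if $\crs(Q_n)=\tau$ and the diameters of the $Q_n$ tend to zero, then $\crs(\sigma Q_n)\to\tau$.

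Otherwise we may assume that the $Q_n$ are positively ordered, converge to a point $\xi$, and satisfy $|\crs(\sigma Q_n)-\tau|>\epsilon>0$. Since $\sigma$ is continuous, after a slight rotation of each $Q_n$ we may also assume that it avoids $\xi$. The two diagonals of $Q_n$ cross, so for suitable frames $g_n$
\[
Q_n=g_n(Q),\qquad Q=(1,e^{i\alpha},-1,-e^{i\alpha}),\qquad\tan^2(\alpha/2)=\tau .
\]
By (\ref{angles}) and the preservation of orientation, $(g_n')^{-1}\sigma Q_n$ converges along a subsequence to $Q$ or to $-Q$. Then $\crs(\sigma Q_n)\to\tau$ along this subsequence, a contradiction.

Now take a sequence of triples $z_1,z_2,z_3$ as in (\ref{sym}), and fix $0<\tau<1$. Moving from $z_3$ away from $z_2$, let $z_4$ be the first point with $|z_3-z_4|=\tau|z_1-z_4|$. Then $(1-\tau)|z_1-z_4|\le|z_1-z_3|$. The four points have cross-ratio $\tau$ and lie in order on an arc whose length tends to zero. Their images also lie in order on a short arc, so $|\sigma z_3-\sigma z_4|<|\sigma z_1-\sigma z_4|$. Therefore
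\[
\frac{|\sigma z_1-\sigma z_2|}{|\sigma z_2-\sigma z_3|}\ge\crs(\sigma z_1,\sigma z_2,\sigma z_3,\sigma z_4)\longrightarrow\tau .
\]
Letting $\tau\to1$ shows that the lower limit of the ratio is at least $1$. Interchanging $z_1$ and $z_3$ gives (\ref{sym}). \qed

\section{Biholomorphic maps}\label{sec-main}

\subsection{Supports of tangent vectors}
By (T1), every tangent space of $AT(M)$ is identified with $\hZ(M)$. For $v\in\hZ(M)$, let $\supp v\subset\partial M$ be the closure of $\{b(x):x\in\Omega,\ L_xv\ne0\}$. Proposition \ref{norm} shows that
\begin{equation}\label{disjoint}
\|v-w\|\ge\|v\|\qquad\text{if }\supp v\cap\supp w=\emptyset .
\end{equation}

Every open arc $I\subset\partial M$ contains the support of a nonzero vector. To see this, take $x$ with $b(x)\in I$. By Lemma \ref{leaf} there is $\mu$ with $L_xv_\mu\ne0$. For a continuous function $\phi$ on $\overline M$ we have $L_yv_{\phi\mu}=\phi(b(y))L_yv_\mu$, because $\phi\circ g\to\phi(b(y))$ locally uniformly as $g\to y\in\Omega$. Choose $\phi$ equal to $1$ at $b(x)$, with $\phi|_{\partial M}$ supported in $I$.

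\begin{lemma}\label{support}
Let $f:M\to M$ be a quasiconformal homeomorphism. For all $p\in AT(M)$ and $v\in\hZ(M)$,
\[
\supp\big(DR_f(p)v\big)=f^{-1}(\supp v).
\]
\end{lemma}

\begin{proof}
Let a net of frames $g_i$ tend to $x\in\Omega$. Choose frames $\tilde g_i$ with $\tilde g_i(0)=f(g_i(0))$. After passing to a subnet, $\tilde g_i\to y\in\Omega$ with $b(y)=f(b(x))$, and $f_i=\tilde g_i^{-1}fg_i$ converges uniformly to a quasiconformal self-map $f_\infty$ of $\D$.

Let $u$ be a quasiconformal self-map of $M$. Normalise $u\circ\tilde g_i$ by a conformal map to get a self-map $u_i$ of $\D$ fixing $0$. Along a further subnet $u_i\to u_\infty$. By (T2), $L_y[u]=[u_\infty]$ and
\[
L_x[u\circ f]=\lim\,[u_i\circ f_i]=[u_\infty\circ f_\infty].
\]
So $L_x\circ R_f=R_{f_\infty}\circ L_y$ on $AT(M)$. Differentiating, we see that $L_xDR_f(p)v\ne0$ implies $L_yv\ne0$. This proves the inclusion $\subset$. The reverse inclusion follows by applying this one to $f^{-1}$ at the point $R_f(p)$.
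\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We regard $AT(M)$ as the set of quasisymmetric homeomorphisms from $\partial M$ to the boundary of a union of discs, modulo post-composition with symmetric ones. We prove the following more general statement.

\begin{proposition}\label{discs}
For every biholomorphic map $F:AT(M)\to AT(M')$ there is a unique quasisymmetric homeomorphism $h:\partial M\to\partial M'$ such that $F[u]=[u\circ h^{-1}]$ for all $u$.
\end{proposition}

\begin{proof}
Given $p\in AT(M)$, choose quasiconformal self-maps $f$ of $M$ and $f'$ of $M'$ with $p=[f]$ and $F(p)=[f']$. The map $R_{f'}^{-1}\circ F\circ R_f$ sends $0$ to $0$. By Lemma \ref{isometry}, its derivative $U_p$ at $0$ is a surjective isometry. Theorems \ref{thm3} and \ref{thm4} give a symmetric homeomorphism $\sigma_p$ with $\supp(U_pv)=\sigma_p(\supp v)$ for all $v$. By Lemma \ref{support},
\begin{equation}\label{hp}
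\supp\big(DF(p)v\big)=h_p(\supp v),\qquad h_p=(f')^{-1}\circ\sigma_p\circ f|_{\partial M}.
\end{equation}

Suppose $h_p\ne h_{p'}$. Then $h_p(I)\cap h_{p'}(I)=\emptyset$ for some open arc $I$. Take a unit vector $v$ supported in $I$. By (\ref{disjoint}) and (\ref{hp}),
\[
\|DF(p)-DF(p')\|\ge\|DF(p)v\|\ge\|DF(p)^{-1}\|^{-1}.
\]
Since $DF$ is continuous in the operator norm, this is impossible for $p'$ near $p$. Thus $h_p$ is locally constant. As $AT(M)$ is connected, $h_p=h$ does not depend on $p$. Because $\sigma_p$ is symmetric,
\[
F[f]=[f']=[\sigma_p\circ f\circ h^{-1}]=[f\circ h^{-1}] .
\]

If $h_1$ and $h_2$ both induce $F$, then $h_2^{-1}\circ h_1$ induces the identity. By Lemma \ref{support} it preserves every support. Every arc contains a nonempty support, so $h_1=h_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The surface $X$ is the interior of a compact bordered surface with finitely many points removed. Identify a collar of each boundary curve conformally with an annulus $\{r<|z|<1\}$ in a copy of $\D$. This identifies $\partial X$ with $\partial M$ for a union of discs $M$. Taking boundary values gives a biholomorphic map
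\begin{equation}\label{reduction}
AT(X)\to AT(M).
\end{equation}
This is a case of the reduction in \cite{Mi}, and we recall the argument.

A quasiconformal map between such surfaces is homotopic, relative to the boundary, to an asymptotically conformal map if and only if its boundary values are symmetric. Necessity is local and is proved in \cite{GS}. For sufficiency, use the asymptotically conformal extension of \cite{GS} near each boundary curve and a conformal map near each puncture. Interpolate with the given map across compact annuli, correcting the homotopy class by Dehn twists in these annuli. So (\ref{reduction}) is well defined and injective.

The map (\ref{reduction}) is induced by restricting a Beltrami coefficient to the collars and extending it by zero. The same operation from $M$ to $X$ induces its inverse. Both operations are linear and preserve the space $L_0^\infty$ of coefficients vanishing at infinity. The projection from the unit ball of $L^\infty/L^\infty_0$ to the asymptotic Teichm\"uller space is holomorphic and has local holomorphic sections \cite{EGL1}. Hence (\ref{reduction}) is biholomorphic.

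Doing the same for $Y$, we deduce the first assertion of the theorem and statement (2) from Proposition \ref{discs}.

For (1), let $h$ be a quasisymmetric self-map of $\partial X$. Any permutation of the boundary curves is realised by an orientation preserving diffeomorphism of the compact bordered surface fixing the punctures. After modifying it in the collars, we obtain a quasiconformal self-map of $X$ with boundary values $h$. So the automorphism induced by $h$ is geometric. \qed

\subsection{Infinite topological type}\label{sec-example}
Let $X=\C\setminus\{2^n:n\ge0\}$. The map $z\mapsto2z$ takes $X$ onto $X\cup\{1\}$, and filling in a puncture induces a biholomorphic map of asymptotic Teichm\"uller spaces \cite{Fu1}. Represent points of $AT(X)$ by quasiconformal maps $u$ of $\C$. Then $F[u]=[u(2\,\cdot)]$ is an automorphism of $AT(X)$. We check that it is not geometric.

Consider the sequence $r_n(u)=u(2^{n+1})/u(2^n)$, which is defined and bounded for large $n$. Modulo sequences tending to zero, it depends only on $[u]\in AT(X)$. This is because a quasiconformal map $w$ of $\C$ whose Beltrami coefficient tends to zero at $\infty$ satisfies $w(tz)/w(t)\to z$ locally uniformly as $t\to\infty$. The map $F$ replaces $r_n$ by $r_{n+1}$.

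Suppose $F=R_f$ for a quasiconformal self-map $f$ of $X$. Then $f(2^n)=2^{\tau(n)}$ for a permutation $\tau$ of $\{0,1,2,\dots\}$. Taking $u$ to be the identity gives $\tau(n+1)=\tau(n)+1$ for large $n$. Since $\tau$ is a bijection, $\tau(n)=n$ for large $n$. So $R_f$ preserves the class of $(r_n(u))$ for every $u$. But $F$ does not preserve it when $u$ is a radial stretch for which $r_n(u)$ alternates between $2$ and $3$. Thus the finiteness assumption in Theorem \ref{thm2} cannot be dropped.

\begin{thebibliography}{99}
\bibitem{Br} W. Brian, \emph{Does $\mathcal P(\omega)/\mathrm{fin}$ know its right hand from its left?}, arXiv:2402.04358.
\bibitem{EG} C. Earle, F. Gardiner, \emph{Geometric isomorphisms between infinite dimensional Teichm\"uller spaces}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem{EGL1} C. Earle, F. Gardiner, N. Lakic, \emph{Asymptotic Teichm\"uller space, I: the complex structure}, Contemp. Math. 256 (2000).
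\bibitem{EGL2} C. Earle, F. Gardiner, N. Lakic, \emph{Asymptotic Teichm\"uller space, II: the metric structure}, Contemp. Math. 355 (2004).
\bibitem{EK} C. Earle, I. Kra, \emph{On isometries between Teichm\"uller spaces}, Duke Math. J. 41 (1974).
\bibitem{EKK} C. Earle, I. Kra, S. Krushkal, \emph{Holomorphic motions and Teichm\"uller spaces}, Trans. Amer. Math. Soc. 343 (1994).
\bibitem{EMS} C. Earle, V. Markovi\'c, D. \v Sari\'c, \emph{Barycentric extension and the Bers embedding for asymptotic Teichm\"uller space}, Contemp. Math. 311 (2002).
\bibitem{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic Flows}, European Math. Soc., 2019.
\bibitem{Fl} A. Fletcher, \emph{On asymptotic Teichm\"uller space}, Trans. Amer. Math. Soc. 362 (2010), 2507--2523.
\bibitem{Fu1} E. Fujikawa, \emph{Biholomorphic maps between asymptotic Teichm\"uller spaces}, RIMS K\^oky\^uroku 1387 (2004).
\bibitem{Fu2} E. Fujikawa, \emph{The action of geometric automorphisms of asymptotic Teichm\"uller spaces}, Michigan Math. J. 54 (2006).
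\bibitem{GL} F. Gardiner, N. Lakic, \emph{Quasiconformal Teichm\"uller Theory}, Amer. Math. Soc., 2000.
\bibitem{GS} F. Gardiner, D. Sullivan, \emph{Symmetric structures on a closed curve}, Amer. J. Math. 114 (1992).
\bibitem{HWW} P. Harmand, D. Werner, W. Werner, \emph{$M$-Ideals in Banach Spaces and Banach Algebras}, Lecture Notes in Math. 1547, Springer, 1993.
\bibitem{La} N. Lakic, \emph{An isometry theorem for quadratic differentials on Riemann surfaces of finite genus}, Trans. Amer. Math. Soc. 349 (1997).
\bibitem{LM} Q. Luo, V. Markovi\'c, \emph{Unique extremality of affine maps on plane domains}, arXiv preprint, March 2025.
\bibitem{Ma} V. Markovi\'c, \emph{Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. 120 (2003).
\bibitem{Mat} K. Matsuzaki, \emph{Problems on infinite dimensional Teichm\"uller spaces} (Japanese), RIMS K\^oky\^uroku 1731 (2011), 28--39.
\bibitem{Mc} C. McMullen, \emph{Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. 97 (1989).
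\bibitem{Mi} H. Miyachi, \emph{A reduction for asymptotic Teichm\"uller spaces}, Ann. Acad. Sci. Fenn. Math. 32 (2007), 55--71.
\bibitem{Ro} H. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies 66 (1971).
\bibitem{Su} D. Su\'arez, \emph{The essential norm of operators in the Toeplitz algebra on $A^p(\mathbb B_n)$}, Indiana Univ. Math. J. 56 (2007).
\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).
\end{thebibliography}

\end{document}
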